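\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\R{\mathbb R}
\def\N{\mathbb N}
\def\Z{\mathbb Z}
\def\P{\mathbb P}
\def\Q{\mathbb Q}
\def\E{\mathbb E}
\def\F{\mathcal F}
\def\A{\mathcal A}
\def\one{\mathbf 1}
\DeclareMathOperator{\osc}{osc}

\begin{document}

\title[Fractional Brownian motion conditioned to stay in a domain]
{Fractional Brownian motion conditioned to stay in a bounded domain:
exact survival asymptotics and Yaglom limit}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study a fractional Brownian motion with Hurst index $H\in(0,1)$, killed
when it leaves a bounded domain of $\R^d$. We prove that the probability of
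surviving up to time $T$ is equivalent to $C\,T^{-d(H-1/2)^2/2}e^{-\lambda T}$.
This gives the exact small ball asymptotics of fractional Brownian motion in
the uniform norm, which for $H\ne1/2$ was known on the logarithmic scale only.
We also show that the law of the process conditioned to survive has a limit,
which does not depend on the starting point. The proof adapts to a process
with long memory a scheme used for killed diffusions. A Girsanov
transformation turns the conditioned law into a Gibbs measure relative to a
simpler process, and an ultracontractive bound makes the initial condition
irrelevant. A renewal structure takes the place of the spectral decomposition.
\end{abstract}

\section{\bf Introduction.}

This paper is devoted to the long time behavior of a fractional Brownian
motion which is killed on the boundary of a bounded set. Our data are
\begin{equation}\label{data}
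H\in(0,1),\qquad \alpha=H-\tfrac12,\qquad s=H+\tfrac12,\qquad
D\subset\R^d\ \hbox{ bounded, open and connected.}
\end{equation}
The process $X$ starts from $0$ and has independent centered Gaussian
coordinates, with $\E(X^i_t-X^i_r)^2=c_H|t-r|^{2H}$. Changing $c_H$ amounts to
dilating $D$, and we choose a convenient value in Section \ref{secref}. For
$x\in D$, we denote by $\P_x$ the law of $Y=x+X$, and we put
$$\tau=\inf\{t\ge0\,;\,Y_t\notin D\}.$$

When $H=1/2$, the spectral theory of the Dirichlet Laplacian shows that
$\P_x(\tau>T)$ is equivalent to a constant times $e^{-\lambda T}$. It also
shows that the law of $Y_T$ conditioned on $\tau>T$ converges. The limit,
called the Yaglom limit, is the normalized ground state. When $H\neq1/2$, the
process is neither Markov nor a semimartingale, and there is no killed
semigroup on $D$ to diagonalize.

By self-similarity, estimating $\P_0(\tau>T)$ for $D=(-1,1)$ is the same as
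estimating $\P(\sup_{t\le1}|X_t|<\varepsilon)$, with $\varepsilon=T^{-H}$. This
is one of the basic examples in the theory of small deviations (see the survey
\cite{LiShao}). Shao \cite{Shao} and Monrad and Rootz\'en \cite{MR} proved that
the logarithm of this probability is of order $-\varepsilon^{-1/H}$. Li and
Linde \cite{LL} proved that
\begin{equation}\label{LiLinde}
\log\P\big(\sup_{t\le1}|X_t|<\varepsilon\big)=-(\kappa+o(1))\,\varepsilon^{-1/H}
\end{equation}
for some $\kappa\in(0,\infty)$, and Lifshits and Simon \cite{LS} extended this
to a large class of norms. For the $\mathbb L^2$ norm the question reduces to
the eigenvalues of the covariance operator, and an equivalent of the
probability itself was obtained by Chigansky and Kleptsyna \cite{CK}. To our
knowledge, no such equivalent was known for the uniform norm for any
$H\ne1/2$. The existence of a Yaglom limit also seems to have been open,
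although it is observed in simulations \cite{VW}. We answer both questions, for
every $H$ and every $D$ as in \eqref{data}.

Our starting point is the treatment of killed Kolmogorov diffusions by Cattiaux
and M\'el\'eard \cite{CM}, which extends the one-dimensional study
\cite{Cat07}. Two ideas are taken from there. The first one is to apply
Girsanov's theorem and to integrate by parts, so that the law of the killed
process becomes a reference law, weighted by a potential and by boundary terms.
The second one is that an ultracontractive bound forces all initial conditions
to have the same conditional limit.

Here the reference process is a moving average of white noise, which has the
local behavior of $X$ and a finite range of dependence. The potential is a pair
interaction decaying like $|t|^{-2-2H}$. It thus has a finite first moment,
which is Ruelle's condition \cite{Ruelle} for one-dimensional systems, and it
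can be handled with cut points, in the spirit of Berbee \cite{Berbee} and of
Nummelin's splitting \cite{Num}. Without interaction, killed moving averages
have a compact transfer operator, a fact used in \cite{AMZ} to compute
persistence exponents. The results that we need on moving averages are stated
and proved in the Appendix. Our main theorem is the following.

\begin{theorem}\label{main}
Assume \eqref{data}, and put
$$\gamma=\frac d2\Big(H-\frac12\Big)^2 .$$
There exist $\lambda>0$, a function $\eta:D\to(0,\infty)$ and a probability
measure $\nu$ on $D$ such that the following holds for all $x\in D$, as
$T\to\infty$.
\begin{itemize}
\item {\bf Survival probability.}
$\ \P_x(\tau>T)\sim\eta(x)\,T^{-\gamma}\,e^{-\lambda T}$.

\item {\bf Yaglom limit.} The law $\P_x(Y_T\in\cdot\,|\,\tau>T)$ converges
weakly to $\nu$.

\item {\bf Process conditioned to survive forever.} For every $t$, the law of
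$(Y_r)_{r\le t}$ under $\P_x(\,\cdot\,|\,\tau>T)$ converges in total variation.
\end{itemize}
In particular, for every norm $\|\cdot\|$ on $\R^d$ there are
$C,\kappa\in(0,\infty)$ such that
\begin{equation}\label{small}
\P\Big(\sup_{t\le1}\|X_t\|\le\varepsilon\Big)\sim
C\,\varepsilon^{\frac{d(H-1/2)^2}{2H}}\,
\exp\big(-\kappa\,\varepsilon^{-1/H}\big)\qquad(\varepsilon\to0).
\end{equation}
\end{theorem}

Thus the decay is purely exponential only in the Brownian case. The power
$\gamma$ depends on $D$ only through the dimension. It will appear as an It\^o
correction, and it is the analogue of the Fisher--Hartwig exponent \cite{FH}
for the covariance of the increments. Let us stress that we do not compute
$\lambda$, so that the value of $\kappa$ in \eqref{LiLinde} remains unknown.

\section{\bf The reference process and the Girsanov formula.}\label{secref}

After a translation we assume that $0\in D$. Processes are extended by $0$ to
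negative times, and a dot denotes the derivative in the sense of
distributions. We write $\hat f(p)=\int e^{-pt}f(t)\,dt$. The fractional
integral $I^a$ and derivative $\mathcal D^s$ are the convolution operators, on
distributions supported in $[0,\infty)$, with symbols $p^{-a}$ and $p^s$. All
operators act coordinatewise, and $(\F_t)$ is the filtration of $Y$.

We use the Molchan--Golosov representation, in the form given by Decreusefond
and \"Ust\"unel \cite{DU}. For a suitable $c_H$ one has
$X_t=\int_0^tK_H(t,r)\,dW_r$. Here $W$ is a Brownian motion, the kernel $K_H$ is
homogeneous of degree $\alpha$, and the associated integral operator is
\begin{equation}\label{MG}
f\mapsto I^1t^{\alpha}I^{\alpha}t^{-\alpha}f\quad(\alpha\ge0),\qquad
f\mapsto I^{2H}t^{-\alpha}I^{-\alpha}t^{\alpha}f\quad(\alpha\le0).
\end{equation}
Let us first describe $\mathcal D^sX$. Comparisons of this kind between $X$ and
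$I^s\dot W$ are studied in \cite{Picard}.

\begin{lemma}\label{lemU}
There is a continuous process $U$ with $U_0=0$ and $\dot U=\mathcal D^sX$. It
satisfies $dU_t=dW_t+b_t\,dt$, where
\begin{equation}\label{defb}
b_t=\frac{\alpha^2}{t}\,U_t-\frac1{t^2}\int_0^tk'(r/t)\,U_r\,dr .
\end{equation}
The function $k$ is smooth on $(0,1]$, with $|k'(u)|\le C/u$ and
$|k''(u)|\le C/u^2$. The vector $b_t$ is centered Gaussian, with
$\E|b_t|^2\le C/t$.
\end{lemma}

\begin{proof}
Let $F$ be the hypergeometric function, and put
$$k(u)=\alpha^2F(1+\alpha,1-\alpha;2;1-u),\qquad
\tilde k(u)=\alpha^2u^{\alpha}F(1+\alpha,1+\alpha;2;1-u).$$
Near $0$, we have $k(u)=A(u)\log u+B(u)$ with $A$ and $B$ analytic, which gives
the bounds on $k'$ and $k''$. We also have $\tilde k(u)=O(u^{-|\alpha|})$, so
that $\tilde k\in\mathbb L^2(0,1)$. For $p>1/2$ let
$$\sigma(p)=\Gamma(p+\alpha)\Gamma(p-\alpha)/\Gamma(p)^2 .$$
Integrating the series term by term and using Gauss's summation formula, we get
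\begin{align*}
\int_0^1u^{p-1}k(u)\,du&=1-F(\alpha,-\alpha;p;1)=1-1/\sigma(p),\\
\int_0^1u^{p-1}\tilde k(u)\,du&=F(\alpha,\alpha;p+\alpha;1)-1=\sigma(p)-1.
\end{align*}
Define $\tilde b_t=t^{-1}\int_0^t\tilde k(r/t)\,dW_r$ and
$U_t=W_t+\int_0^t\tilde b_r\,dr$. We have to check that
$I^{s}U=I^1X$, and that $\tilde b$ is given by \eqref{defb}.

By the stochastic Fubini theorem, all these processes are of the form
$t^a\int_0^tf(r/t)\,dW_r$ with $f\in\mathbb L^2(0,1)$. Since $f$ is determined
by its Mellin transform, it is enough to check the two identities when $W_t$
is replaced by $t^p$, $p>1/2$. Then $U_t$ becomes $\sigma(p)t^p$ and
$\tilde b_t$ becomes $p(\sigma(p)-1)t^{p-1}$. Since $k(1)=\alpha^2$, an
integration by parts shows that the right hand side of \eqref{defb} becomes
$p\sigma(p)(1-1/\sigma(p))t^{p-1}$, which is the same. In both cases of
\eqref{MG}, $X_t$ becomes
$\frac{p\,\Gamma(p-\alpha)}{(p+\alpha)\Gamma(p)}\,t^{p+\alpha}$. Its primitive
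is $\sigma(p)\frac{\Gamma(p+1)}{\Gamma(p+s+1)}\,t^{p+s}$, which is
$I^s(\sigma(p)t^p)$.
\end{proof}

We now truncate the kernel of $I^s$, in such a way that it remains invertible.

\begin{lemma}\label{lemg}
There is a function $g\in\mathbb L^2$, supported in $[0,1]$, smooth on
$(0,\infty)$ and equal to $t^{\alpha}/\Gamma(s)$ for small $t>0$, such that
$\hat g$ has no zero in $\{{\rm Re}\,p\ge0\}$. Moreover:
\begin{itemize}
\item The operator $L$ with symbol $1/\hat g$ is causal. Its kernel is the sum
of a compactly supported distribution and of a Schwartz function.
\item One has $L=\mathcal D^s+\beta\,*\,$, where $\beta$ is smooth on $\R$,
vanishes on $\R_-$, and satisfies $|\beta^{(j)}(t)|\le C_j(1+|t|)^{-1-s}$ for
all $j\ge0$.
\item The even function $J$ with Fourier transform
$|\hat g(i\xi)|^{-2}-|\xi|^{2s}$ satisfies $|J(t)|\le C(1+|t|)^{-1-2s}$.
\end{itemize}
\end{lemma}

\begin{proof}
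Let $g_1(t)=t^{s/2-1}\chi_1(t)/\Gamma(s/2)$ for $t>0$, where $\chi_1$ is smooth
and nonincreasing, equal to $1$ near $0$ and to $0$ on $[1/2,\infty)$. For
$a\ge0$ we can write $e^{-at}g_1(t)=\int_t^\infty m(r)\,dr$ with $m\ge0$. Hence,
for $\xi\ne0$,
$$-{\rm Im}\,\hat g_1(a+i\xi)=\int_0^\infty\frac{1-\cos\xi r}{\xi}\,m(r)\,dr\ne0,$$
while $\hat g_1(a)>0$. The function $g=g_1*g_1$ then has the first properties.

The difference $t_+^\alpha/\Gamma(s)-g(t)$ is smooth on $\R$, and is a power of
$t$ for $t\ge1$. Repeated integrations by parts show that $p^{-s}-\hat g(p)$
and its derivatives decrease faster than any power as $|p|\to\infty$ in
$\{{\rm Re}\,p\ge0\}$. The same is therefore true for
$\hat\beta(p)=1/\hat g(p)-p^s$. As $\hat\beta$ is holomorphic in the
half-plane, $\beta$ is smooth and vanishes on $\R_-$. The function
$1/\hat g(i\xi)$ is smooth and its $j$-th derivative is $O(|\xi|^{s-j})$ at
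infinity, which gives the statement on the kernel of $L$.

Finally, let $\chi_2\in C_c^\infty(\R)$ be equal to $1$ near $0$. Up to
Schwartz functions, the Fourier transforms of $\beta$ and $J$ are
$-\chi_2(\xi)(i\xi)^s$ and $-\chi_2(\xi)|\xi|^{2s}$. These are the transforms of
homogeneous distributions of degrees $-1-s$ and $-1-2s$ convolved with a
Schwartz function, and the bounds follow.
\end{proof}

Define $V$ on $(0,\infty)$, up to a constant, by $\dot V=LY$. Then
$Y=g*LY$, that is
\begin{equation}\label{MA}
Y_t=\int_{t-1}^tg(t-r)\,dV_r\qquad(t>1).
\end{equation}
Since $Y=(x+X)\one_{\R_+}$, Lemma \ref{lemU} gives, on $(0,\infty)$,
\begin{equation}\label{eqV}
dV=dU+(\ell+v)\,dt=dW+(b+\ell+v)\,dt,\qquad
\ell_t=\frac{x\,t^{-s}}{\Gamma(-\alpha)},\quad v=\beta*Y .
\end{equation}
Here $\ell=0$ if $\alpha=0$.

Fix an integer $n_0\ge3$, which will be chosen in Lemma \ref{lemR}. The path
$Y$ is a causal function of $(Y_t)_{t\le n_0}$ and of
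$(V_t-V_{n_0})_{t\ge n_0}$. So is the drift in \eqref{eqV}. Because
$v=(\beta*g)*LY$ with $\beta*g$ smooth, this drift is defined and continuous in
time for every continuous continuation of $V$. We may thus apply
\cite[Theorem 7.7]{LipShi}, conditionally on $\F_{n_0}$. On each $\F_T$, the law
$\P_x$ is equivalent to the law $\Q$ under which
\begin{itemize}
\item $(Y_t)_{t\le n_0}$ has the same distribution as under $\P_x$,
\item $(V_t-V_{n_0})_{t\ge n_0}$ is a Brownian motion independent of $\F_{n_0}$,
\end{itemize}
and
\begin{equation}\label{girs}
\log\frac{d\P_x}{d\Q}\Big|_{\F_T}
=\int_{n_0}^T(b+\ell+v)\cdot dV-\frac12\int_{n_0}^T|b+\ell+v|^2\,dt .
\end{equation}

Our next task is to remove the stochastic integral from \eqref{girs}. We cut
the paths into blocks, putting for $0\le u\le1$
$$Y_{[j]}(u)=Y_{j-1+u},\qquad \omega_j(u)=V_{j-1+u}-V_{j-1},$$
and we denote by $\|\omega_j\|_\infty$ the uniform norm. We also put
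$$e_t=b_t+\ell_t-\alpha^2U_t/t=\ell_t-t^{-2}\int_0^tk'(r/t)\,U_r\,dr,$$
which is of class $C^1$, and
\begin{equation}\label{defR}
R_n=\Big[\frac{\alpha^2|U_t|^2}{2t}+e_t\cdot U_t\Big]_{t=n_0}^{t=n}
+\int_{n_0}^n\Big(\frac{\alpha^2|U_t|^2}{2t^2}-e'_t\cdot U_t
+\frac{|\ell_t|^2-|b_t|^2}2\Big)dt .
\end{equation}

\begin{proposition}\label{propdens}
Let $n\ge n_0+2$ be an integer and $y=Y\one_{[0,n]}$. On $\{\tau>n\}$,
$$\frac{d\P_x}{d\Q}\Big|_{\F_n}=\Big(\frac n{n_0}\Big)^{-\gamma}
\exp\Big(\frac12\langle y,J*y\rangle+S^-+S^+\big(y(n+\cdot),\omega_n\big)+R_n\Big).$$
The variable $S^-$ is $\F_{n_0+1}$-measurable, does not depend on $n$, and
satisfies $|S^-|\le C(1+\|\omega_{n_0+1}\|_\infty)$. The function $S^+$ depends
neither on $x$ nor on $n_0$. There are $\epsilon_k\to0$ such that, for all
$y:\R_-\to D$,
\begin{equation}\label{estS}
\begin{aligned}
|S^+(y,\omega)|&\le C(1+\|\omega\|_\infty),\\
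|S^+(y,\omega)-S^+(y\one_{[-k,0]},\omega)|&\le\epsilon_k(1+\|\omega\|_\infty).
\end{aligned}
\end{equation}
\end{proposition}

\begin{proof}
Using $dV-v\,dt=dU+\ell\,dt$, we write \eqref{girs} as
\begin{equation}\label{split}
\int_{n_0}^nv\cdot\big(dV-\tfrac12v\,dt\big)
+\int_{n_0}^n(b+\ell)\cdot dU+\frac12\int_{n_0}^n(|\ell|^2-|b|^2)\,dt .
\end{equation}
Recall that $b+\ell=\alpha^2U/t+e$. It\^o's formula gives
$$\int_{n_0}^n\frac{U\cdot dU}{t}=\Big[\frac{|U_t|^2}{2t}\Big]_{n_0}^n
+\int_{n_0}^n\frac{|U_t|^2}{2t^2}\,dt-\frac d2\log\frac n{n_0}.$$
After integrating $e\cdot dU$ by parts, we see that the last two terms of
\eqref{split} add up to $R_n-\gamma\log(n/n_0)$.

Let us turn to the first term. For a bounded path $y$ and a smooth function
$\varphi$, put
$$v^y=\beta*y,\qquad
\mathcal E(y;\varphi)=\langle y,L^*(\varphi v^y)\rangle
-\frac12\int\varphi\,|v^y|^2\,dt ,$$
where $L^*$ is the adjoint of $L$. If $y$ has compact support, Plancherel's
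formula and the identity $1/\hat g-\hat\beta=p^s$ give
$\mathcal E(y;1)=\frac12\langle y,J*y\rangle$.

Let $\chi$ be smooth, equal to $0$ on $(-\infty,-1]$ and to $1$ on $\R_+$. The
function $\varphi_0=1-\chi(\cdot-n)-\chi(n_0-\cdot)$ is supported in $[n_0,n]$.
For $y=Y\one_{[0,n]}$, causality gives
$\int\varphi_0\,v\cdot(dV-\frac12v\,dt)=\mathcal E(y;\varphi_0)$. The announced
formula follows, with
\begin{align*}
S^-&=-\mathcal E\big(y;\chi(n_0-\cdot)\big)
+\int_{n_0}^{n_0+1}\chi(n_0-t)\,v_t\cdot\big(dV_t-\tfrac12v_t\,dt\big),\\
S^+(y,\omega)&=-\mathcal E(y;\chi)
+\int_{-1}^0\chi(t)\,v^y_t\cdot\big(d\omega(1+t)-\tfrac12v^y_t\,dt\big).
\end{align*}
The integrals against $dV$ and $d\omega$ have smooth integrands and are
estimated by parts. On $\{\tau>n\}$, the function $\chi(n_0-\cdot)v$ is
supported in $[0,n_0+1]$ and has bounded derivatives of every order. This and
causality give the statements on $S^-$.

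For $S^+$ we use two consequences of Lemma \ref{lemg}. If $y$ is bounded and
vanishes on $(-k,\infty)$, $k\ge0$, then every derivative of $v^y$ is
$O((k+t+2)^{-s})$ for $t\ge-1$. Next, for $r\le0$, the quantity
$(1+r^2)|L^*(\chi v^y)(r)|$ is bounded by a constant times the uniform norms of
finitely many derivatives of $\chi v^y$. Since $2s>1$, the first bound in
\eqref{estS} follows. For the second one, write $y=y\one_{[-k,0]}+y'$ and
expand. Every term containing $y'$ is at most
$$C(1+\|\omega\|_\infty)\Big(k^{-1}+k^{-s}
+\int_{-1}^\infty(k+t+2)^{-s}(t+2)^{-s}\,dt\Big),$$
and the last factor goes to $0$ as $k\to\infty$.
\end{proof}

\section{\bf Existence and uniqueness of the Yaglom limit at integer times.}
\label{secint}

We are now in the setting of the Appendix. Under $\Q$, the blocks $\omega_j$,
$j>n_0$, are independent Brownian paths. By \eqref{MA}, $Y_{[j]}$ is a function
of $(\omega_{j-1},\omega_j)$ for $j\ge n_0+2$. The event $\{\tau>n_0+1\}$ has
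positive probability under $\P_x$, hence under $\Q$. Finally,
$$\frac12\langle y,J*y\rangle=\sum_{1\le i\le j\le n}\Phi_{j-i}(Y_{[i]},Y_{[j]}),$$
where $\Phi_k(y,y')=\int_0^1\!\int_0^1J(k+u'-u)\,y(u)\cdot y'(u')\,du\,du'$ for
$k\ge1$, and $\Phi_0$ is half of the same expression. For paths in $D$ we have
$|\Phi_k|\le a_k:=C(1+k)^{-1-2s}$, and $\sum ka_k<\infty$ because $2s>1$.

Theorem \ref{thmB} thus applies to the measures
$$M_n=\one_{\{\tau>n\}}\exp\Big(\sum_{1\le i\le j\le n}
\big(\Phi_{j-i}(Y_{[i]},Y_{[j]})+a_{j-i}\big)\Big)\,\Q,\qquad
\mu_n=\frac{M_n}{M_n(1)} .$$
Under $\P_x$, the process $U$ is of order $\sqrt t$, and $R_n$ diverges in
general. The point is that $U$ is much smaller under $\mu_n$.

\begin{lemma}\label{lemR}
If $n_0$ is large enough, there are $K<\infty$ and $\F_k$-measurable variables
$R^{(k)}$ such that, for all $n\ge k\ge n_0+2$,
$$\mu_n\big(e^{6|R_n|}\big)\le K,\qquad \mu_n\big(e^{6|R^{(k)}|}\big)\le K,$$
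and $\sup_{n\ge k}\mu_n(|R_n-R^{(k)}|^2)\to0$ as $k\to\infty$.
\end{lemma}

\begin{proof}
Fix $\theta$ with $\max(0,-\alpha)<\theta<1/2$. In this proof, the constants
$C_1,C_2,\dots$ do not depend on $n_0$.

We first show that, on $\{\tau>n\}$ and for $1\le t\le n$,
\begin{equation}\label{Upath}
|U_t|\le C_1\big(t^\theta+\osc_{[t-1,t]}U\big).
\end{equation}
Let $\psi$ be smooth on $\R_+$, equal to $1$ near $0$ and to $0$ on
$[1,\infty)$. We have $U=\psi*\dot U+((1-\psi)\one_{\R_+})*\mathcal D^sX$. An
integration by parts bounds the first term by a multiple of the oscillation.
The second term is the convolution of $X$ with
$\mathcal D^s((1-\psi)\one_{\R_+})$, which is smooth and $O((1+u)^{-s})$. Since
$X$ is bounded by the diameter of $D$ and $\theta>\max(0,1-s)$, we get
\eqref{Upath}.

On $\{\tau>n\}$, the drifts $\ell$ and $v$ are bounded on $[1,n]$. By
\eqref{eqV},
$$\osc_{[t-1,t]}U\le\osc_{[t-1,t]\cap[0,n_0]}U+\osc_{[t-1,t]\cap[n_0,\infty)}V+C_2 .$$
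Let $\xi$ be one of the two oscillations on the right, or $|U_t|/\sqrt t$ with
$t\le1$. Since $dU=dW+b\,dt$ on $[0,n_0]$, with $b_t$ Gaussian and
$\E|b_t|^2\le C/t$, there is $C_3$ such that $\Q(e^{\xi^2/C_3})\le2$. Each such
$\xi$ is either $\F_{n_0}$-measurable, or a function of two consecutive blocks
$\omega_j$, $j>n_0$. Theorem \ref{thmB}(2) gives
$\mu_n(e^{\xi^2/C_3})\le K$, for some $K\ge2$ which may depend on $n_0$.

Consider the Orlicz norm
$N(\xi)=\inf\{a>0\,;\,\mu_n(e^{|\xi|^2/a^2})\le K\}$, for which $N(1)\le2$. We
have shown that $N(U_t)\le C_4t^\theta$ for $0<t\le n$. By Minkowski's
inequality, $N(\int_0^t|U_r|\,dr/r)\le C_4t^\theta/\theta$. The bounds on $k'$
and $k''$ then give, for $1\le t\le n$,
$$N(b_t)+N(e_t)+|\ell_t|\le C_5\,t^{\theta-1},\qquad N(e'_t)\le C_5\,t^{\theta-2}.$$
Hence, by \eqref{defR}, $|R_n|$ is bounded by an integral of products
$|\xi|\,|\xi'|$ with $N(\xi),N(\xi')\le1$, against a deterministic measure of
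mass at most $C_6n_0^{2\theta-1}$. Each of these products satisfies
$\mu_n(e^{|\xi||\xi'|})\le K$. We choose $n_0$ such that
$C_6n_0^{2\theta-1}\le1/6$, and Jensen's inequality gives
$\mu_n(e^{6|R_n|})\le K$.

Define $R^{(k)}$ by keeping, in \eqref{defR}, only the boundary term at $n_0$
and the integral over $[n_0,k]$. The same bound holds for $R^{(k)}$. For
$R_n-R^{(k)}$, the corresponding measure has mass at most $C_6k^{2\theta-1}$,
which proves the last statement.
\end{proof}

We can now treat the integer times.

\begin{theorem}\label{thmint}
There is $\lambda\in\R$ such that, for all $x\in D$, the sequence
$n^\gamma e^{\lambda n}\P_x(\tau>n)$ has a limit $\eta(x)\in(0,\infty)$. For
every $m$, the laws of $(Y_t)_{0\le t\le m}$ and of $(Y_{n-t})_{0\le t\le m}$
under $\P_x(\,\cdot\,|\,\tau>n)$ converge in total variation. The second limit
does not depend on $x$.
\end{theorem}

\begin{proof}
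Let $\lambda_0$ be as in Theorem \ref{thmB}, and $\lambda=\lambda_0+\sum_ka_k$.
This number does not depend on $x$. Since $\sum ka_k<\infty$, we have
$$\sum_{1\le i\le j\le n}a_{j-i}=n\sum_{k\ge0}a_k-\sum_{k\ge0}ka_k+o(1).$$
Put $\Theta_n=S^-+S^+(y(n+\cdot),\omega_n)+R_n$. By Proposition
\ref{propdens} and Theorem \ref{thmB}(1), there are constants $c_n$, with a
limit in $(0,\infty)$, such that for every bounded $\F_n$-measurable $G$,
\begin{equation}\label{key}
n^\gamma e^{\lambda n}\,\E_x\big(G\,\one_{\{\tau>n\}}\big)
=c_n\,\mu_n\big(G\,e^{\Theta_n}\big).
\end{equation}
We approximate $\Theta_n$ by $\Theta_k^-+\Theta_k^+$, where
$$\Theta_k^-=S^-+R^{(k)},\qquad
\Theta_k^+=S^+\big(y(n+\cdot)\one_{[-k,0]},\omega_n\big).$$
The first variable is $\F_k$-measurable. For large $n$, the second one is a
fixed function of $(\omega_{n-k},\dots,\omega_n)$.

By Theorem \ref{thmB}(2), the variables $\|\omega_{n_0+1}\|_\infty$ and
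$\|\omega_n\|_\infty$ have exponential moments of all orders under $\mu_n$,
bounded in $n$. Proposition \ref{propdens}, Lemma \ref{lemR} and H\"older's
inequality show that $\mu_n(e^{2|\Theta_n|})$ and
$\mu_n(e^{2|\Theta^-_k+\Theta^+_k|})$ are bounded in $n$ and $k$. They also show
that $\Theta_n-\Theta_k^--\Theta_k^+$ goes to $0$ in $\mathbb L^2(\mu_n)$ as
$k\to\infty$, uniformly in $n\ge k$. Therefore
\begin{equation}\label{approx}
\lim_{k\to\infty}\ \sup_{n\ge k}\
\mu_n\big(\big|e^{\Theta_n}-e^{\Theta_k^-+\Theta_k^+}\big|\big)=0 .
\end{equation}

Let $G^-$ be a function of $(Y_t)_{t\le m}$ and $G^+$ a function of
$(Y_{n-t})_{t\le m}$, both bounded by $1$. For $k\ge\max(m,n_0+2)$, Theorem
\ref{thmB}(3) and the moment bound give, uniformly in $G^\pm$,
$$\lim_{n\to\infty}\mu_n\big(G^-G^+e^{\Theta_k^-+\Theta_k^+}\big)
=\mu_k^-\big(G^-e^{\Theta_k^-}\big)\,\mu_k^+\big(G^+e^{\Theta_k^+}\big).$$
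By \eqref{approx}, $\mu_n(G^-G^+e^{\Theta_n})$ converges uniformly in $G^\pm$.
For $G^\pm=1$ the limit is positive, because
$\mu_n(e^{\Theta_n})\ge e^{-\mu_n(|\Theta_n|)}$. In view of \eqref{key}, all the
convergences are proved. Finally,
$$\lim_{n\to\infty}\E_x(G^+\,|\,\tau>n)
=\lim_{k\to\infty}\frac{\mu_k^+(G^+e^{\Theta_k^+})}{\mu_k^+(e^{\Theta_k^+})},$$
and neither $\mu_k^+$ nor $\Theta_k^+$ depends on $x$.
\end{proof}

\section{\bf Explicit asymptotics - Small balls.}

It remains to pass to continuous time, which is done by self-similarity.

\begin{proof}[Proof of Theorem \ref{main}]
Since $D$ is bounded, the upper bound of \cite{MR,Shao} shows that
$\P_x(\tau>T)$ decays at least exponentially. Hence $\lambda>0$.

Let $\delta=2^{-j}$. Applying Theorem \ref{thmint} to the domain
$\delta^{-H}D$, we see that its conclusions hold for $D$ along the lattice
$\delta\N$. As this lattice contains $\N$, the rate $\lambda$, the constant
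$\eta(x)$ and the limit laws are the same for all $j$.

For $T>0$, let $T'$ be the first point of $\delta\N$ after $T$. We have
$$\P_x(\tau>T')\le\P_x(\tau>T)\le\P_x(\tau>T'-\delta).$$
All limit points of $T^\gamma e^{\lambda T}\P_x(\tau>T)$ thus lie between
$e^{-\lambda\delta}\eta(x)$ and $e^{\lambda\delta}\eta(x)$. Letting
$\delta\to0$ proves the first assertion.

The same inequalities show that $\P_x(\,\cdot\,|\,\tau>T)$ and
$\P_x(\,\cdot\,|\,\tau>T')$ differ by at most $1-e^{-\lambda\delta}+o(1)$ on
every event. The third assertion follows.

Let $\bar\nu$ be the limit law of $(Y_{n-t})_{0\le t\le1}$, which is carried by
continuous paths $\zeta$ in $D$, and let $\nu$ be the law of $\zeta(0)$. If $f$
is bounded and uniformly continuous, then
$$\limsup_{T\to\infty}\big|\E_x(f(Y_T)\,|\,\tau>T)-\nu(f)\big|
\le2\|f\|_\infty(1-e^{-\lambda\delta})
+\int\sup_{t\le\delta}|f(\zeta(t))-f(\zeta(0))|\,d\bar\nu(\zeta).$$
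The right hand side goes to $0$ with $\delta$, which proves the second
assertion.

Take for $D$ the open unit ball of $\|\cdot\|$ and $T=\varepsilon^{-1/H}$. Then
$\P(\sup_{t\le1}\|X_t\|<\varepsilon)=\P_0(\tau>T)$, and we get \eqref{small}
with a strict inequality in the event. The right hand side of \eqref{small} is
continuous in $\varepsilon$, so that the same equivalent holds for the closed
ball.
\end{proof}

\begin{remark}
Replace $X$ by the Riemann--Liouville process
$\Gamma(s)^{-1}\int_0^t(t-r)^\alpha\,dW_r$. Then $U=W$ and $b=0$, so that the
term $\alpha^2U/t$ and its It\^o correction disappear. Nothing else changes in
the proof, and Theorem \ref{main} holds with $\gamma=0$ and with the same
$\lambda$ and $\nu$. The equality of the two rates is known for small balls
\cite{LL}. The two probabilities themselves differ by a factor of order
$T^{-\gamma}$.
\end{remark}

\appendix

\section{\bf Killed moving averages and their killing rate.}

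Let $D$ be a bounded connected open set containing the ball $\{|z|\le\rho\}$,
and let $g$ and $L$ be as in Lemma \ref{lemg}. For a Brownian path $\omega$ on
$[0,1]$, we put
$$\Psi^0\omega(u)=\int_0^ug(u-r)\,d\omega(r),\qquad
\Psi^1\omega(u)=\int_0^1g(1+u-r)\,d\omega(r).$$
These are continuous Gaussian processes on $[0,1]$, with $\Psi^0\omega(0)=0$,
$\Psi^0\omega(1)=\Psi^1\omega(0)$ and $\Psi^1\omega(1)=0$. The sets
$$\A_\epsilon=\{\omega\,;\,\|\Psi^0\omega\|_\infty<\epsilon,\
\|\Psi^1\omega\|_\infty<\epsilon\}$$
have positive Wiener measure, and we write $\A=\A_{\rho/2}$.

In this section, $(\omega_j)_{j\in\Z}$ are independent Brownian paths. They are
the increments on $[j-1,j]$ of a Brownian motion $V$, and $Y=g*\dot V$ has
blocks
\begin{equation}\label{block}
Y_{[j]}=\Psi^0\omega_j+\Psi^1\omega_{j-1}.
\end{equation}
Note that $Y_{[j]}$ stays in $D$ as soon as $\omega_{j-1}$ and $\omega_j$ are
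in $\A$.

We are given measurable functions $\Phi_k$ of two paths in $D$, with
$|\Phi_k|\le a_k$ and $\sum_k(k+1)a_k<\infty$. We define $f_{ij}\ge0$ and the
weights $w_{[m,n]}$ by
$$1+f_{ij}=e^{\Phi_{j-i}(Y_{[i]},Y_{[j]})+a_{j-i}},\qquad
w_{[m,n]}=\prod_{m\le j\le n}\one_{\{Y_{[j]}\subset D\}}
\prod_{m\le i\le j\le n}(1+f_{ij}).$$
The weight of an empty interval is $1$. The total interaction across any point
is bounded, so that
\begin{equation}\label{mult}
w_{[m,l]}\,w_{[l+1,n]}\le w_{[m,n]}\le C\,w_{[m,l]}\,w_{[l+1,n]},\qquad
w_{[l,l]}\le C .
\end{equation}
Let us introduce the free and the pinned partition functions
$$Z_n=\E\,w_{[1,n]},\qquad
u_n=\E\big(\one_\A(\omega_0)\,\one_\A(\omega_{n-1})\,w_{[1,n-1]}\big)\quad(n\ge1),
\qquad u_0=1.$$

We expand the product of the $(1+f_{ij})$ as a sum over sets of pairs $(i,j)$,
called bonds. A configuration is made of the $\omega_j$ and of a set of bonds.
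We say that $l$ is a \emph{cut} if $\omega_{l-1}$ and $\omega_l$ are in $\A$,
and if no bond $(i,j)$ satisfies $i\le l\le j$. At a cut the constraint on
$Y_{[l]}$ is automatic. The weight is then the product of a function of
$(\omega_j)_{j<l}$ and of a function of $(\omega_j)_{j\ge l}$. Let $q_n$ be the
part of $u_n$ which comes from configurations with no cut in $[1,n-1]$. Then
\begin{equation}\label{renew}
u_n=\sum_{l=1}^nq_l\,u_{n-l},\qquad q_1=\P(\omega_0\in\A)>0 .
\end{equation}
In particular $u_{n+m}\ge u_nu_m$. Since $u_n\le C^n$, there is
$\lambda_0\in\R$ such that
\begin{equation}\label{rate}
\lim_{n\to\infty}u_n^{1/n}=e^{-\lambda_0},\qquad u_n\le e^{-\lambda_0n}.
\end{equation}

We have to compare $Z_n$ and $u_n$. We first show that a surviving path can be
brought back to $\A$. Define
$$\pi_K(\omega)=\P\big(Y_{[1]},\dots,Y_{[K]}\subset D,\ \omega_K\in\A_{\rho/4}
\ \big|\ \omega_0=\omega\big).$$

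\begin{lemma}\label{lemsteer}
For every $\epsilon>0$ there are $K$ and $\delta>0$ such that the set
$$\mathcal B=\{\omega\,;\,\Psi^0\omega(1)\in D,\ \pi_K(\omega)<\delta\}$$
has Wiener measure at most $\epsilon$.
\end{lemma}

\begin{proof}
It is enough to show that $\pi_K(\omega)>0$ for all large $K$ when
$\Psi^0\omega(1)\in D$. Let $\xi=\Psi^1\omega$, extended by $0$ after time $1$.
Choose a continuous path in $D$ which starts from $\xi(0)$ and is equal to $0$
after time $1$. Its difference with $\xi$ is a uniform limit of functions in
$C_c^\infty(0,1)$. Hence there is $z\in C_c^\infty(0,1)$ such that $\xi+z$ stays
on $\R_+$ at a positive distance from $D^c$.

The function $h=Lz$ is a Schwartz function vanishing on $\R_-$, and $g*h=z$.
With $h_K=h\one_{[0,K-1]}$, the function $g*h_K$ converges uniformly to $z$. Let
$K$ be large and $\epsilon'$ small. If the first $K$ blocks of $V-\int h_K$ are
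in $\A_{\epsilon'}$, then $Y$ stays in $D$ on $[0,K]$ and
$\omega_K\in\A_{\rho/4}$. This event has positive probability, by the
Cameron--Martin theorem.
\end{proof}

The argument cannot be reversed in time, because $L$ is causal. At the left end
we shall modify the path on one block only, at the price of shifting the noise
at all later times. Shifts of this kind are used in \cite{Hairer} to couple
equations driven by a fractional Brownian motion.

\begin{lemma}\label{lemharnack}
For every $K_0$ there are $K$ and $c>0$ such that, for all large $n$,
$$Z_{n-2}\le K_0Z_n\quad\Longrightarrow\quad u_{n+K+2}\ge c\,Z_n .$$
\end{lemma}

\begin{proof}
Assume that $Z_{n-2}\le K_0Z_n$, and let $\P^n=w_{[1,n]}\P/Z_n$. By
\eqref{mult} we have $w_{[1,n]}\le Cw_{[2,n-1]}$, and the right hand side is
independent of $(\omega_0,\omega_n)$. The law of $(\omega_0,\omega_n)$ under
$\P^n$ thus has a density bounded by $CK_0$. Moreover, $\Psi^0\omega_0(1)$ and
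$\Psi^0\omega_n(1)$ are in $D$, $\P^n$-almost surely.

By inner regularity and Lemma \ref{lemsteer}, we can find $K$, $\delta$ and a
compact set $\mathcal K$ of continuous paths $\zeta$ with $\zeta(0)=0$ and
$\zeta(1)\in D$, all independent of $n$, such that
$$\P^n\big(\Psi^0\omega_0\in\mathcal K,\ \pi_K(\omega_n)\ge\delta\big)\ge1/2 .$$
For each $\zeta\in\mathcal K$, there are $z\in C_c^\infty(0,1)$ and
$\epsilon\in(0,\rho/2)$ such that $\zeta+z$ stays at distance more than
$2\epsilon$ from $D^c$. The set $\mathcal K$ is covered by a finite number of
the corresponding balls, with center $\zeta$ and radius $\epsilon$. For one of
them, the event
$$E=\big\{\omega_{-1}\in\A_\epsilon,\ \|\Psi^0\omega_0-\zeta\|_\infty<\epsilon,\
\omega_{n+K}\in\A_{\rho/4}\big\}$$
satisfies
\begin{equation}\label{lowE}
\E\big(\one_E\,w_{[1,n+K]}\big)\ge c\,Z_n .
\end{equation}
We used here the lower bound in \eqref{mult}, and the fact that $w_{[1,n+K]}$
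does not depend on $\omega_{-1}$.

We now regard $z$ as a function supported in $(-1,0)$, the time interval of
$Y_{[0]}$. Let $h=Lz$, and add $h\one_{[-1,n+K]}$ to $\dot V$. The block
$\omega_{-1}$ is unchanged, and $Y$ becomes $Y+z$ up to time $n+K$. Hence
$Y_{[1]},\dots,Y_{[n+K]}$ are unchanged, and on $E$ the new block $Y_{[0]}$ stays
in $D$. As $h$ decreases rapidly, on $E$ the new block $\omega_{n+K}$ is in $\A$
when $n$ is large. The Cameron--Martin formula yields
\begin{align*}
u_{n+K+2}&=\E\big(\one_\A(\omega_{-1})\one_\A(\omega_{n+K})\,w_{[0,n+K]}\big)\\
&\ge\E\Big(\one_E\,w_{[1,n+K]}
\exp\Big(-\int_{-1}^{n+K}h\cdot dV-\frac12\|h\|_2^2\Big)\Big).
\end{align*}
The stochastic integral is equal to $\langle L^*h,Y^\circ\rangle$, where
$Y^\circ=g*(\dot V\one_{[-1,n+K]})$. The nonzero blocks of $Y^\circ$ are
$\Psi^0\omega_0$, $Y_{[1]},\dots,Y_{[n+K]}$ and $\Psi^1\omega_{n+K}$. They are
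bounded by a constant on $E\cap\{w_{[1,n+K]}>0\}$. Since $L^*h$ is integrable,
the exponential is bounded from below on this event. Only finitely many
functions $h$ are involved, and we conclude with \eqref{lowE}.
\end{proof}

\begin{theorem}\label{thmA}
One has $ce^{-\lambda_0n}\le Z_n\le Ce^{-\lambda_0n}$, and
$e^{\lambda_0n}u_n$ converges to a limit $u_\infty>0$.
\end{theorem}

\begin{proof}
Apply Lemma \ref{lemharnack} with $K_0=e^{2\lambda_0}$. For every large $n$,
either $e^{\lambda_0n}Z_n\le e^{\lambda_0(n-2)}Z_{n-2}$, or
$e^{\lambda_0n}Z_n\le C$ by \eqref{rate}. The upper bound follows by induction.

Dropping one block in \eqref{mult}, we get $Z_{n+m-1}\le CZ_{n-1}Z_{m-1}$ with
$C\ge1$. The sequence $CZ_{n-1}$ is thus submultiplicative, and it is larger
than $u_n$. Fekete's lemma and \eqref{rate} give
$CZ_{n-1}\ge e^{-\lambda_0n}$.

The ratio $Z_{n-2}/Z_n$ is therefore bounded, and a second application of Lemma
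\ref{lemharnack} shows that $e^{\lambda_0n}u_n$ is bounded away from $0$. By
\eqref{rate}, its generating function is finite on $[0,1)$, and it is infinite
at $1$. Then \eqref{renew} gives $\sum_le^{\lambda_0l}q_l=1$. Since $q_1>0$, the
renewal theorem \cite[Chapter XIII]{Feller} shows that $e^{\lambda_0n}u_n$
converges.
\end{proof}

\section{\bf Yaglom limit for killed moving averages.}

\subsection{\bf The general result.}

We now allow an arbitrary initial segment. On a filtered space
$(\Omega,(\F_j),\Q)$, let $Y_{[j]}$, $j\ge1$, be adapted continuous paths. For
$j>n_0$, let $\omega_j$ be an $\F_j$-measurable Brownian path, independent of
$\F_{j-1}$. We assume that
\begin{itemize}
\item \eqref{block} holds for $j\ge n_0+2$, and
$Y_{[n_0+1]}(1)=\Psi^0\omega_{n_0+1}(1)$,
\item $\Q(Y_{[1]},\dots,Y_{[n_0+1]}\subset D)>0$.
\end{itemize}
The weights are defined as before, and we put $M_n=w_{[1,n]}\Q$ and
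$\mu_n=M_n/M_n(1)$.

\begin{theorem}\label{thmB}
Under these assumptions, the following holds.
\begin{enumerate}
\item The sequence $e^{\lambda_0n}M_n(1)$ has a limit in $(0,\infty)$.
\item There is $C$ such that $\mu_n(G)\le C\,\Q(G)$ for all $n$, and for all
$G\ge0$ which is either $\F_{n_0}$-measurable or a function of
$(\omega_j,\omega_{j+1})$ for some $j>n_0$.
\item For every $k>n_0$, the joint law under $\mu_n$ of $\F_k$ and of
$(\omega_{n-k},\dots,\omega_n)$ converges in total variation to a product
$\mu_k^-\otimes\mu_k^+$.
\end{enumerate}
The rate $\lambda_0$ and the laws $\mu_k^+$ depend neither on $n_0$ nor on the
initial segment.
\end{theorem}

\subsection{\bf The ultracontractive bound.}

By \eqref{mult}, we have $w_{[1,n]}\le Cw_{[n_0+2,n]}$. For $j>n_0$, we also have
$w_{[1,n]}\le Cw_{[1,j-1]}\,w_{[j+3,n]}$, where the intervals are intersected
with $[1,n]$. In the first bound, the right hand side is independent of
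$\F_{n_0}$. In the second one, the two factors and $(\omega_j,\omega_{j+1})$ are
independent. Theorem \ref{thmA} thus gives
\begin{equation}\label{ultra}
M_n(G)\le C\,e^{-\lambda_0n}\,\Q(G)
\end{equation}
for all $G$ as in (2). This bound on the density plays the part that
ultracontractivity has in \cite{CM}. It shows that (2) is a consequence of (1).

\subsection{\bf Convergence and uniqueness of the limit.}

Fix $k>n_0$, and decompose $M_n$ according to the first cut $i$ and to the last
cut $j$ in $[k+1,n-k]$. We introduce two families of finite measures.
\begin{itemize}
\item For $i>k$, $\mathsf l_i$ is the measure induced on $\F_k$ by the
configurations on $[1,i-1]$ which satisfy $\omega_{i-1}\in\A$ and have no cut in
$[k+1,i-1]$.
\item For $m\ge k$, $\mathsf r_m$ is the measure induced on
$(\omega_{m-k},\dots,\omega_m)$ by the configurations on $[1,m]$ of the model of
Appendix A which satisfy $\omega_0\in\A$ and have no cut in $[1,m-k]$.
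\end{itemize}
The measures $\mathsf r_m$ do not involve the initial segment. By the
factorization at cuts, the joint measure of $\F_k$ and of
$(\omega_{n-k},\dots,\omega_n)$ under $M_n$ is
\begin{equation}\label{decomp}
\sum_{k<i\le j\le n-k}u_{j-i}\ \mathsf l_i\otimes\mathsf r_{n-j}\ +\ \mathsf n_n ,
\end{equation}
where $\mathsf n_n$ comes from the configurations with no cut in $[k+1,n-k]$.

Put $\mathsf l=\sum_ie^{\lambda_0i}\,\mathsf l_i$ and
$\mathsf r=\sum_me^{\lambda_0m}\,\mathsf r_m$. The measure $\mathsf r$ is not
zero, since all the $\omega_j$ may lie in $\A$. The measure $\mathsf l$ is not
zero either. Indeed, by our assumptions and Lemma \ref{lemsteer}, the path can
survive the initial segment and then reach $\A$. By \eqref{ultra} with $G=1$,
Theorem \ref{thmA} and Fatou's lemma, we have
$u_\infty\,\mathsf l(1)\,\mathsf r(1)\le C$. Both measures are thus finite. By
dominated convergence, the sum in \eqref{decomp}, multiplied by
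$e^{\lambda_0n}$, converges in total variation to
$u_\infty\,\mathsf l\otimes\mathsf r$.

It remains to prove that $e^{\lambda_0n}\mathsf n_n(1)\to0$. Let $\epsilon>0$,
and take $K$, $\delta$ and $\mathcal B$ from Lemma \ref{lemsteer}. By
\eqref{ultra}, the configurations with $\omega_n\in\mathcal B$ contribute at
most $C\epsilon e^{-\lambda_0n}$ to $\mathsf n_n(1)$. All the other ones satisfy
$\pi_K(\omega_n)\ge\delta$. We extend them by $K$ surviving blocks, with
$\omega_{n+K}\in\A$ and with no new bond. The extended configurations still have
no cut in $[k+1,n-k]$. Decomposing them according to their first cut after $k$,
and counting $n+K+1$ as a cut, we obtain
$$\mathsf n_n(1)\le C\epsilon\,e^{-\lambda_0n}
+\frac1\delta\sum_{i=n-k+1}^{n+K+1}\mathsf l_i(1)\,u_{n+K+1-i}.$$
The last sum has $K+k+1$ terms, and $e^{\lambda_0i}\,\mathsf l_i(1)\to0$. Hence
$\limsup_ne^{\lambda_0n}\mathsf n_n(1)\le C\epsilon$, and $\epsilon$ is
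arbitrary.

This proves (1) and (3), with $\mu_k^-=\mathsf l/\mathsf l(1)$ and
$\mu_k^+=\mathsf r/\mathsf r(1)$. The proof of Theorem \ref{thmB} is complete.
\qed

\begin{thebibliography}{99}

\bibitem{AMZ} F. Aurzada, S. Mukherjee and O. Zeitouni. Persistence exponents
in Markov chains. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 57 (2021).

\bibitem{Berbee} H. Berbee. Chains with infinite connections: uniqueness and
Markov representation. \emph{Probab. Theory Related Fields} 76 (1987).

\bibitem{Cat07} P. Cattiaux, P. Collet, A. Lambert, S. Mart\'inez,
S. M\'el\'eard and J. San Mart\'in. Quasi-stationary distributions and diffusion
models in population dynamics. \emph{Ann. Probab.} 37 (2009).

\bibitem{CM} P. Cattiaux and S. M\'el\'eard. Competitive or weak cooperative
stochastic Lotka--Volterra systems conditioned to non-extinction. arXiv preprint
(2008); \emph{J. Math. Biol.} 60 (2010).

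\bibitem{CK} P. Chigansky and M. Kleptsyna. Exact asymptotics in eigenproblems
for fractional Brownian covariance operators. \emph{Stochastic Process. Appl.}
128 (2018).

\bibitem{DU} L. Decreusefond and A. S. \"Ust\"unel. Stochastic analysis of the
fractional Brownian motion. \emph{Potential Anal.} 10 (1999).

\bibitem{Feller} W. Feller. \emph{An introduction to probability theory and its
applications}, Vol. I, third edition. Wiley, 1968.

\bibitem{FH} M. E. Fisher and R. E. Hartwig. Toeplitz determinants: some
applications, theorems, and conjectures. \emph{Adv. Chem. Phys.} 15 (1968).

\bibitem{Hairer} M. Hairer. Ergodicity of stochastic differential equations
driven by fractional Brownian motion. \emph{Ann. Probab.} 33 (2005).

\bibitem{LL} W. V. Li and W. Linde. Existence of small ball constants for
fractional Brownian motions. \emph{C. R. Acad. Sci. Paris S\'er. I} 326 (1998).

\bibitem{LiShao} W. V. Li and Q.-M. Shao. Gaussian processes: inequalities,
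small ball probabilities and applications. In \emph{Handbook of Statistics} 19.
North-Holland, 2001.

\bibitem{LS} M. Lifshits and T. Simon. Small deviations for fractional stable
processes. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 41 (2005).

\bibitem{LipShi} R. S. Liptser and A. N. Shiryaev. \emph{Statistics of random
processes I}, second edition. Springer, 2001.

\bibitem{MR} D. Monrad and H. Rootz\'en. Small values of Gaussian processes and
functional laws of the iterated logarithm. \emph{Probab. Theory Related Fields}
101 (1995).

\bibitem{Num} E. Nummelin. A splitting technique for Harris recurrent Markov
chains. \emph{Z. Wahrsch. Verw. Gebiete} 43 (1978).

\bibitem{Picard} J. Picard. Representation formulae for the fractional Brownian
motion. In \emph{S\'eminaire de Probabilit\'es XLIII}. Springer, 2011.

\bibitem{Ruelle} D. Ruelle. Statistical mechanics of a one-dimensional lattice
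gas. \emph{Comm. Math. Phys.} 9 (1968).

\bibitem{Shao} Q.-M. Shao. A note on small ball probability of a Gaussian
process with stationary increments. \emph{J. Theoret. Probab.} 6 (1993).

\bibitem{VW} T. Vojta and A. Warhover. Probability density of fractional
Brownian motion and the fractional Langevin equation with absorbing walls.
\emph{J. Stat. Mech.} (2021).

\end{thebibliography}

\end{document}
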